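# Short characteristic vectors, theta divisors, and definite four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every indecomposable positive definite integral lattice of rank $n$ has a characteristic covector of norm at most $(2n+1)/3$. This answers a question of Elkies from 1995, with a nearly optimal constant. It implies that every rational homology 3-sphere bounds only finitely many smooth definite intersection forms up to stabilization, as conjectured by Choe and Park. The proof turns a lattice without short characteristic vectors into a very singular theta divisor. Our analysis of such divisors also completes the proof of the conjecture that an irreducible theta divisor on a $g$-dimensional abelian variety has multiplicity at most $(g+1)/2$ at every point.

## 1. Introduction

A *lattice* $\Lambda$ is positive definite and integral, and the *norm* of $x$ is $x\cdot x$. A covector $\xi\in\Lambda^*$ is *characteristic* if $\xi\cdot x\equiv x\cdot x \pmod 2$ for all $x\in\Lambda$. Let $\mu(\Lambda)$ be the least norm of a characteristic covector, and put
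$$\delta(\Lambda)=\operatorname{rank}\Lambda-\mu(\Lambda).$$
This invariant is additive under orthogonal sums, vanishes on $\mathbb Z$, and lies in $8\mathbb Z$ when $\Lambda$ is unimodular. Every lattice splits as $\mathbb Z^r\oplus\Lambda_0$, where $\Lambda_0$ has no vectors of norm 1.

Frøyshov [F] showed that $\delta$ is bounded on the intersection forms of smooth definite 4-manifolds with a given rational homology sphere as boundary. Nicolaescu [N] calls $\delta$ the *Elkies invariant* and computes this bound for lens spaces. In [N, §2.4] he records the belief that $\delta$ measures complexity: up to stabilization, only finitely many unimodular forms should have $\delta\le 8k$.

This is a question of Elkies [E2]. Let $N_k$ be the supremum of the ranks of unimodular lattices with $\delta\le 8k$ and no vectors of norm 1. Is $N_k$ finite? The known results are as follows.

- $N_0=0$ and $N_1=23$ (Elkies [E1, E2]). Sums of copies of the shorter Leech lattice $O_{23}$ give $N_k\ge 23k$.
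- $N_2\le 89$ and $N_3\le 8\,388\,630$ (Gaulter [G1, G2]).
- For $k=2$ and minimum norm at least 3, the rank is at most 46 (Nebe and Venkov [NV]).

To my knowledge, finiteness was open for every $k\ge4$.

**Theorem A.** *Let $\Lambda$ be a lattice of rank $n$ and of any determinant.*

1. *If $\Lambda$ is indecomposable, then $\mu(\Lambda)\le(2n+1)/3$. If moreover $\Lambda$ is not unimodular, then $\mu(\Lambda)\le 2n/3$.*
2. *If $\Lambda$ has no vectors of norm 1, then $n\le\frac{49}{16}\,\delta(\Lambda)$.*

*In particular, for every $k\ge 0$,*
$$23k\le N_k\le 24.5\,k .$$

Thus $N_2\le49$ and $N_3\le73$. As Elkies points out in [E2], a bound on $N_k$ also answers his parallel question for self-dual codes.

Choe and Park [CP] conjectured that every rational homology sphere $Y$ bounds only finitely many smooth negative definite forms up to stabilization. They proved this when $Y$ also bounds a positive definite manifold, and it was known when the correction terms $d(Y,\mathfrak t)$ are small. Write $d_{\max}(Y)=\max_{\mathfrak t}d(Y,\mathfrak t)$.

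**Theorem B.** *Let $X$ be a smooth, compact, oriented, negative definite 4-manifold whose boundary is a rational homology sphere $Y$. Then its intersection form is $\langle-1\rangle^r\oplus Q_0$, with*
$$\operatorname{rank}Q_0\le\tfrac{49}{4}\,d_{\max}(Y).$$
*For fixed $Y$, only finitely many forms occur, up to adding summands $\langle -1\rangle$.*

The proofs pass through algebraic geometry. Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $g$. Put $\Sigma_m=\{x:\operatorname{mult}_x\Theta\ge m\}$, with the convention $\dim\emptyset=-\infty$.

**Theorem C.** *If $(A,\Theta)$ is indecomposable, then $\dim\Sigma_m\le g-2m+1$ for all $m\ge1$. In particular,*
$$\operatorname{mult}_x\Theta\le\frac{g+1}{2}\qquad\text{for all }x .$$
*If $(A,\Theta)$ is not a hyperelliptic Jacobian and $m\ge2$, then either $\dim\Sigma_m\le g-2m$, or $g=2m-1$ and $\Sigma_m$ is a single point.*

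The first part settles [CM, Question 4.7] and [Gr, Conjecture 5.12]. It was known for $g\le5$ by work of Casalaina-Martin, and for isolated singularities by Mustață and Popa [MuP]. Meng and Popa [MeP] recently proved it for $g\le6$, for $m\le3$, and when $\dim\operatorname{Sing}\Theta$ is at most 2 or equal to $g-3$. They also deduced Theorem C from the conjectural classification of generic vanishing subschemes. We do not need that classification.

**What is new.** There are two new ingredients.

- A unimodular lattice of rank $n$ with $\delta=8k$ gives a theta divisor on an $n$-dimensional ppav with a point of multiplicity at least $n-12k$. An averaged version handles arbitrary determinants (Proposition 5).
- If a theta divisor is too singular, it is a sum $Z+V$ of symmetric generic vanishing subvarieties. We show that the difference map on $Z\times V$ contracts the ramification divisor of the sum map. This forces $\dim\operatorname{Sing}\Theta=g-3$, and it is incompatible with a scalar symmetry of order four (Proposition 2).

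Theorems A and B use only refereed results, together with one short argument from [MeP] that we reproduce. Theorem C also uses [MeP, HJ] for the case $\dim\operatorname{Sing}\Theta=g-3$.

## 2. Preliminaries on theta divisors

In §§2–3, $(A,\Theta)$ is an indecomposable ppav of dimension $g$, translated so that $\Theta=-\Theta$. Subvarieties are reduced and irreducible. Automorphisms of $A$ fix the origin, and all tangent spaces of $A$ are identified with $T_0A$.

Let $\theta=[\Theta]$, and let $\gamma_j=\theta^{g-j}/(g-j)!$ be the minimal class of dimension $j$. Write $*$ for the Pontryagin product. Then
$$\theta\cdot\gamma_j=(g-j+1)\,\gamma_{j-1},\qquad \gamma_j*\gamma_l=\binom{j+l}{j}\gamma_{j+l}.\tag{1}$$
The Fourier–Mukai transform $\Phi$ is compatible with Chern characters. On cohomology it gives isomorphisms $H^{2g-2j}\to H^{2j}$ sending $\gamma_j$ to $(-1)^j\gamma_{g-j}$. See [BL, Chapter 16] for these facts.

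A sheaf $F$ is $IT_0$ if $H^j(F\otimes\alpha)=0$ for all $j>0$ and all $\alpha\in\operatorname{Pic}^0A$. It is $GV$ if $\{\alpha:H^j(F\otimes\alpha)\ne0\}$ has codimension at least $j$ for every $j$. A $d$-dimensional subvariety is *geometrically nondegenerate* if no nonzero decomposable holomorphic $d$-form on $A$ restricts to zero on it. The *theta dual* of a closed subscheme $Z$ is
$$V(Z)=\{a\in A: Z_{\rm red}+a\subset\Theta\},$$
taken here with its reduced structure.

We use the following published results.

**(EL)** [EL, Theorem 1] The irreducible divisor $\Theta$ is normal and has rational singularities. In particular $\dim\operatorname{Sing}\Theta\le g-3$.

**(H)** [MuP, in particular Theorems E and 28.2] The first Hodge ideal $J=I_1(\Theta)\subset\mathcal O_A$ is trivial away from $\operatorname{Sing}\Theta$ and is preserved by automorphisms that preserve $\Theta$. The sheaf $J(2\Theta)$ is $IT_0$. If $\Theta$ has multiplicity $m$ along a subvariety $W$ of codimension $r$ in $A$, then $J$ lies in the symbolic power $\mathcal I_W^{(q)}$, where $q=\min(m-1,\,2m-r)$.

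**(GV)** Let $1\le d\le g-2$ and $e=g-1-d$.

- **(a)** [S, Theorem 1] If $\Theta=Y+Y'$ for subvarieties of dimensions $d$ and $e$, then $Y$ is geometrically nondegenerate.
- **(b)** [PP, Lemma 4.4] If $Y$ is a geometrically nondegenerate subvariety of dimension $d$, then $\dim V(Y)\le e$.
- **(c)** [PP, Theorem 5.2; S, Theorems 2 and 8] Let $Z$ be a closed subscheme of dimension $d$ with a geometrically nondegenerate $d$-dimensional component. If $\mathcal I_Z(\Theta)$ is $GV$, then $Z$ is integral, $V(Z)$ is irreducible of dimension $e$, and $\mathcal I_{V(Z)}(\Theta)$ is $GV$. Consequently $\mathcal I_{V(Z)}(2\Theta)$ is $IT_0$ [PP].

The next statement is due independently to Meng–Popa [MeP] and Huang–Jiang [HJ]. We follow the argument of [MeP].

**Proposition 1.** *Let $Z\subset A$ be a nonempty closed subscheme of dimension $d\le g-2$ such that $\mathcal I_Z(2\Theta)$ is $IT_0$. If $d=0$, then $Z$ is a reduced point. If $d\ge1$, then $Z$ and $V=V(Z)$ are integral, $V$ has dimension $e=g-1-d$, and*
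$$\operatorname{ch}\mathcal O_Z(\Theta)=\sum_{j\le d}\gamma_j,\qquad \operatorname{ch}\mathcal O_V(\Theta)=\sum_{j\le e}\gamma_j.\tag{2}$$

*Proof.* We first show that $\Phi(\mathcal I_Z(\Theta))$ is supported on $V$. Let $a\notin V$, let $M$ be the line bundle of the translate $\Theta-a$, and put $F=\mathcal I_Z\otimes M$. A generator $s$ of $H^0(M)$ is nonzero at some point $x\in Z$.

Let $\sigma:A\times A\to A$ be addition. The Fourier transform of $\sigma_*(M\boxtimes M)$ is the line bundle $\Phi(M)^{\otimes2}$, so this sheaf is simple. Exchange of the two factors therefore acts on it by a scalar. The scalar is 1, because $s\boxtimes s$ is fixed.

Local sections of $\sigma_*(F\boxtimes M)$, viewed as sections of $M\boxtimes M$, vanish on $\{x\}\times A$. By symmetry they also vanish on $A\times\{x\}$. Hence $\sigma_*$ kills the restriction map $F\boxtimes M\to F\boxtimes M|_x$. Neither sheaf has higher direct images; for the first, this follows from the $IT_0$ hypothesis. So the restriction map is zero on cohomology. By Künneth it is also the isomorphism
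$$H^j(F)\otimes H^0(M)\longrightarrow H^j(F)\otimes M|_x .$$
Thus $H^j(F)=0$ for all $j$, which proves the claim about the support. In particular $\chi(\mathcal O_Z(\Theta))=1$, which settles the case $d=0$.

Now let $d\ge1$. The component of $\operatorname{ch}\mathcal I_Z(\Theta)$ of dimension $d+1$ is $\gamma_{d+1}$, so $\operatorname{ch}_{d+1}\Phi(\mathcal I_Z(\Theta))=\pm\gamma_e$. Hence $\gamma_e$ is a rational combination of classes of $e$-dimensional subvarieties $V_l\subset V$.

Let $Y$ be a $d$-dimensional component of $Z_{\rm red}$. By (1),
$$[Y]*\gamma_e*\gamma_1=(e+1)\,\frac{\theta^d\cdot Y}{d!}\,[A]\ne0 .$$
So $[Y]*[V_l]\neq0$ for some $l$, and then $Y+V_l=\Theta$. By (GV)(a) and (b), $Y$ is geometrically nondegenerate and $\operatorname{codim}V\ge d+1$.

It follows that $\operatorname{ch}_j\Phi(\mathcal I_Z(\Theta))=0$ for $j\le d$. So the components of $\operatorname{ch}\mathcal I_Z(\Theta)$ of dimension at most $d$ vanish, which is (2) for $Z$. Also $H^j(\mathcal I_Z(\Theta)\otimes\alpha)=0$ for $j>d+1$, so $\mathcal I_Z(\Theta)$ is $GV$. Now (GV)(c) applies. It gives the assertions on integrality and dimension, and it allows us to repeat the argument for $V$. ∎

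## 3. Sums, differences, and multiplicities

The model for the next proposition is a hyperelliptic curve $C$ of genus 3. The sum map $C\times C\to\Theta$ ramifies along the diagonal, and the difference map contracts the diagonal to the singular point of $\Theta$.

**Proposition 2.** *Let $Z,V\subset A$ be subvarieties of dimensions $d,e\ge1$, with $d+e=g-1$. Assume that $Z+V\subset\Theta$, that $V=-V$, and that (2) holds. Then:*

1. *$\dim\operatorname{Sing}\Theta=g-3$.*
2. *$V$ is not invariant under any automorphism of $A$ that acts on $T_0A$ as multiplication by $i=\sqrt{-1}$.*

*Proof.* For part 1 let $U=\{\pm1\}$. For part 2, suppose that such an automorphism preserves $V$, and let $U=\{\pm1,\pm i\}$. In both cases $U$ acts on $A$ by scalars and preserves $V$ and the class $\theta$.

Let $p:\tilde Z\to A$ and $q:\tilde V\to A$ be projective resolutions of $Z$ and $V$. Put $X=\tilde Z\times\tilde V$. For $\zeta\in U$ define
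$$f_\zeta:X\to\Theta,\qquad f_\zeta(z,v)=p(z)+\zeta\, q(v).$$
By (2), $[Z]=\gamma_d$ and $[V]=\gamma_e$. So by (1), $f_\zeta$ is surjective and generically finite, of degree $N=\binom{g-1}{d}$. At every point of $X$, the image of $df_\zeta$ in $T_0A$ is $\operatorname{im}dp+\operatorname{im}dq$. Thus
$$\text{the rank of } df_\zeta\text{ does not depend on }\zeta.\tag{3}$$

*Step 1: ramification divisors.* Since $\Theta$ has rational singularities, a local generator of $\omega_\Theta\cong\mathcal O_\Theta(\Theta)$ is a regular top form on a resolution of $\Theta$. The rational map from $X$ to that resolution is defined outside codimension two, so the form pulls back to a regular form on the corresponding open subset of $X$.

We obtain a nonzero map $f_\zeta^*\omega_\Theta\to\omega_X$. Its zero divisor $R_\zeta$ is effective, with class
$$[R_\zeta]=K_X-f_\zeta^*\theta .$$
Over the smooth locus of $\Theta$, the support of $R_\zeta$ is exactly the locus where $df_\zeta$ has rank less than $g-1$.

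*Step 2: canonical classes.* By (1) and (2), the component of $\operatorname{ch}\mathcal O_Z$ of dimension $d-1$ is
$$\gamma_{d-1}-\theta\cdot\gamma_d=-(e+1)\gamma_{d-1}.$$
The sheaves $R^jp_*\mathcal O_{\tilde Z}$ with $j>0$ have support of dimension at most $d-2$. The sheaf $p_*\mathcal O_{\tilde Z}/\mathcal O_Z$ defines an effective $(d-1)$-cycle $E$, possibly zero. Grothendieck–Riemann–Roch gives $-\frac12p_*K_{\tilde Z}=-(e+1)\gamma_{d-1}+[E]$. The same argument applies to $V$, so
$$p_*K_{\tilde Z}=2(e+1)\gamma_{d-1}-2[E],\qquad q_*K_{\tilde V}=2(d+1)\gamma_{e-1}-2[E'],\tag{4}$$
with $E$ and $E'$ effective or zero.

*Step 3: $f_\zeta$ contracts $R_{-\zeta}$.* For a divisor class $D$ on $X$, put
$$\deg_\zeta D=\frac{g-1}{N}\cdot\frac{(f_{\zeta*}D)\cdot\theta^{g-2}}{\gamma_{g-2}\cdot\theta^{g-2}},$$
where the intersections are taken on $A$. A prime divisor $D$ has $\deg_\zeta D\ge0$. Equality holds exactly when $f_\zeta$ *contracts* $D$, meaning $\dim f_\zeta(D)<g-2$.

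By (1),
$$\gamma_{d-1}*\gamma_e=\frac{Nd}{g-1}\gamma_{g-2},\qquad \gamma_d*\gamma_{e-1}=\frac{Ne}{g-1}\gamma_{g-2}.$$
Let $\theta_1,\theta_2$ be the pullbacks of $p^*\theta,q^*\theta$ to $X$. Then
$$\deg_\zeta\theta_1=d(e+2),\qquad \deg_\zeta\theta_2=e(d+2),\qquad \deg_\zeta f_\zeta^*\theta=2(g-1).$$
The parallelogram law $f_\zeta^*\theta+f_{-\zeta}^*\theta=2\theta_1+2\theta_2$ now gives
$$\deg_\zeta f_{-\zeta}^*\theta=4de+2(g-1).$$
On the other hand, (4) gives
$$\deg_\zeta K_X\le 2(e+1)d+2(d+1)e=4de+2(g-1).$$
Thus $\deg_\zeta R_{-\zeta}\le0$. Since $R_{-\zeta}$ is effective, equality holds, and
$$\deg_\zeta R_{-\zeta}=0,\qquad \deg_\zeta R_\zeta=4de>0.\tag{5}$$

*Step 4: proof of part 1.* By (5), some component $\Gamma$ of $R_1$ is not contracted by $f_1$. Let $x$ be a general point of $\Gamma$.

By (EL), $f_1(x)$ is a smooth point of $\Theta$, so $df_1$ has rank at most $g-2$ at $x$. By generic smoothness, $df_1$ is injective on $T_x\Gamma$, so the rank is exactly $g-2$. By (3), the kernel of $df_\zeta$ at $x$ is a line for every $\zeta\in U$.

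If $f_\zeta(\Gamma)\not\subset\operatorname{Sing}\Theta$, it follows that $\Gamma$ is a component of $R_\zeta$. By (5), therefore,
$$f_\zeta(\Gamma)\not\subset\operatorname{Sing}\Theta\quad\Longrightarrow\quad f_{-\zeta}\text{ contracts }\Gamma.\tag{6}$$
Since $f_1$ does not contract $\Gamma$, we get $f_{-1}(\Gamma)\subset\operatorname{Sing}\Theta$. The kernel of $df_{-1}$ at $x$ is only a line, so $\dim f_{-1}(\Gamma)\ge g-3$. Together with (EL), this proves part 1. It also shows that $f_{-1}$ contracts $\Gamma$.

*Step 5: proof of part 2.* Write a generator of the kernel of $df_1$ at $x$ as $(s,t)$, with $s$ tangent to $\tilde Z$ and $t$ tangent to $\tilde V$. Then $(\zeta s,t)$ generates the kernel of $df_\zeta$. As $x$ is general, $f_\zeta$ contracts $\Gamma$ if and only if $(\zeta s,t)\in T_x\Gamma$.

By (6) and (EL), at least one of $f_i$ and $f_{-i}$ contracts $\Gamma$. So $T_x\Gamma$ contains $(-s,t)$ and one of the vectors $(\pm is,t)$. It therefore contains $(s,0)$ and $(0,t)$, and hence $(s,t)$. Then $f_1$ contracts $\Gamma$, a contradiction. ∎

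We now apply the first Hodge ideal, following the strategy of [MuP, MeP].

**Theorem 3.** *Assume one of the following:*

- *(i) $\dim\operatorname{Sing}\Theta<g-3$;*
- *(ii) $\Theta$ is invariant under an automorphism of $A$ acting on $T_0A$ as multiplication by $i$.*

*Then for each $m\ge2$, either $\dim\Sigma_m\le g-2m$, or $g=2m-1$ and $\Sigma_m$ is a single point. In particular, $\Theta$ has multiplicity at most $g/2$ everywhere, except possibly at one point, where the multiplicity is $(g+1)/2$.*

*Proof.* Let $Z$ be the subscheme defined by the ideal $J$ of (H). By (EL), $\dim Z\le g-3$.

Suppose $\dim Z\ge1$. Every automorphism that preserves $\Theta$ preserves $Z$, and hence $V=V(Z)$. By Proposition 1, the pair $Z,V$ satisfies the hypotheses of Proposition 2. Part 1 of that proposition contradicts (i), and part 2 contradicts (ii). So $\dim Z\le 0$, and by Proposition 1, $Z$ is empty or a reduced point.

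Let $W$ be a component of $\Sigma_m$ of codimension $r\le2m-1$, and let $m'\ge m$ be the multiplicity along $W$. Then $J\subset\mathcal I_W^{(q)}$ with $q=\min(m'-1,2m'-r)\ge1$. So $W=Z$ is a point, $r=g$, and $q=1$ because $Z$ is reduced.

Thus $2m'-g=1$ or $m'=2$. If $m'=2$, then $g\le 3$, while (EL) gives $g\ge3$. In both cases $g=2m'-1$. Since $g\le2m-1$, we get $g=2m-1$. Every component of $\Sigma_m$ then has codimension at most $2m-1$, so $\Sigma_m=Z$.

The last assertion follows for $g\ge2$. For $g=1$ it holds because $\Theta$ is a single point. ∎

**Proof of Theorem C.** The case $m=1$ is trivial. If $\dim\operatorname{Sing}\Theta<g-3$, apply Theorem 3.

Otherwise $\dim\operatorname{Sing}\Theta=g-3$. A ppav with this property is a hyperelliptic Jacobian. This was conjectured by Beauville and is proved in [MeP] and [HJ, Theorem 1.1], both using [Ch]. For a hyperelliptic Jacobian, Riemann's singularity theorem identifies $\Sigma_m$ with $W^{m-1}_{g-1}$. This locus has dimension $g-2m+1$ when that number is nonnegative, and is empty otherwise. ∎

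## 4. From characteristic vectors to multiplicities

Let $L$ be a unimodular lattice of rank $n$. Choose a characteristic vector $w\in L$ and put $u=w/2$. Extend the inner product bilinearly to $L_{\mathbb C}$. For $a,b\in L_{\mathbb R}$, $z\in L_{\mathbb C}$ and $\operatorname{Im}\tau>0$, set
$$\vartheta_{a,b}(\tau,z)=\sum_{x\in L+a}\exp\big(\pi i\tau\,x\cdot x+2\pi i\,x\cdot(z+b)\big).$$

Write $\doteq$ for equality up to a constant of modulus 1 that is independent of $\tau$ and $z$. Up to $\doteq$, the function $\vartheta_{a,b}$ depends only on $a,b$ modulo $L$. The congruence $l\cdot l/2\equiv l\cdot u\pmod 1$ for $l\in L$, and Poisson summation, give respectively
$$\vartheta_{a,b}(\tau+1,z)\doteq\vartheta_{a,\,a+b+u}(\tau,z),\tag{7}$$
$$\vartheta_{a,b}(-1/\tau,z/\tau)\doteq(\tau/i)^{n/2}e^{\pi i\,z\cdot z/\tau}\,\vartheta_{b,-a}(\tau,z).\tag{8}$$

Let $A_L=L_{\mathbb C}/(L+iL)$, and let $\Theta_L$ be the zero divisor of $\vartheta_{0,0}(i,\cdot)$. If $Q$ is a Gram matrix of $L$, this function is Riemann's theta function with period matrix $iQ$, evaluated at $Qz$. Since $Q$ is unimodular, $(A_L,\Theta_L)$ is a ppav of dimension $n$. Its Hermitian form is $z\cdot\overline{z'}$.

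We will use Eichler's theorem: a lattice is the orthogonal sum of indecomposable sublattices in exactly one way [MH, Chapter II, §6].

**Lemma 4.** *The divisor $\Theta_L$ is invariant under multiplication by $i$. If $L$ is indecomposable, so is $(A_L,\Theta_L)$.*

*Proof.* Invariance follows from (8) with $a=b=0$ and $\tau=i$.

A product decomposition of $(A_L,\Theta_L)$ splits $L_{\mathbb C}$ into two orthogonal complex subspaces, and splits $L+iL$ accordingly. For the real part of the Hermitian form, $L+iL$ is the orthogonal sum of the indecomposable lattices $L$ and $iL$. By Eichler's theorem, $L$ lies in one of the two subspaces. That subspace is complex, so it is all of $L_{\mathbb C}$. ∎

For $a\in L_{\mathbb R}/L$, let $\rho(a)$ be the least norm in the coset $a$. Thus $\mu(L)=4\rho(u)$. The next argument extends Elkies's use of modular forms in [E1] to Taylor coefficients in $z$.

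**Proposition 5.** *Let $G\subset L_{\mathbb R}/L$ be a finite subgroup of order $h$, and let $S=u+G$. Let $\bar m$ be the average multiplicity of $\Theta_L$ at the $h^2$ distinct points $ia+b$, for $a,b\in S$. Then*
$$\frac4h\sum_{a\in S}\rho(a)\le\frac{n+2\bar m}{3}.$$

For $G=0$ and $\delta(L)=8k$, this says that $\Theta_L$ has multiplicity at least $n-12k$ at $(1+i)u$.

*Proof.* Choose representatives for $S$, and put
$$P(\tau,z)=\prod_{a,b\in S}\vartheta_{a,b}(\tau,z).$$
Since $2u\in L$, the maps $(a,b)\mapsto(a,a+b+u)$ and $(a,b)\mapsto(b,-a)$ permute $S\times S$. By (7) and (8),
$$P(\tau+1,z)\doteq P(\tau,z),\qquad P(-1/\tau,z/\tau)\doteq(\tau/i)^{nh^2/2}e^{\pi ih^2z\cdot z/\tau}P(\tau,z).$$

Expand $P$ as a power series in $z$. Among the monomials whose coefficient is not identically zero in $\tau$, choose one of least degree $M$. Call its coefficient $\varphi(\tau)$.

The function $\vartheta_{a,b}(i,z)$ is $\vartheta_{0,0}(i,z+ia+b)$ times a nowhere vanishing function. So $P(i,\cdot)$ vanishes to order exactly $h^2\bar m$ at 0, and $M\le h^2\bar m$.

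Put $\kappa=nh^2/2+M$. By minimality of $M$, the exponential factor does not affect the terms of degree $M$. Hence
$$|\varphi(\tau+1)|=|\varphi(\tau)|,\qquad|\varphi(-1/\tau)|=|\tau|^\kappa|\varphi(\tau)|.$$
Let $\eta$ be Dedekind's function. Then $\varphi/\eta^{2\kappa}$ is holomorphic, is not identically zero, and has $SL_2(\mathbb Z)$-invariant modulus. By the maximum principle, it cannot tend to zero uniformly as $y=\operatorname{Im}\tau\to\infty$.

For $z$ bounded and $y\ge1$, we have $\vartheta_{a,b}=O(e^{-\pi y\rho(a)})$ uniformly. Cauchy's estimates give
$$\varphi(\tau)=O\Big(\exp\Big(-\pi y\,h\sum_{a\in S}\rho(a)\Big)\Big),$$
whereas $|\eta|^{2\kappa}\sim e^{-\pi y\kappa/6}$. Therefore
$$h\sum_{a\in S}\rho(a)\le\frac\kappa6\le\frac{h^2(n+2\bar m)}{12}.\qquad∎$$

**Corollary 6.** *If $L$ is indecomposable, then the average of $4\rho$ over $u+G$ is at most $(2n+1)/3$. If $G\ne0$, it is at most $2n/3$.*

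*Proof.* By Lemma 4, Theorem 3(ii) applies to $\Theta_L$. So $\bar m\le(n+1)/2$.

Suppose $G\neq0$. If none of the $h^2$ points has multiplicity greater than $n/2$, then $\bar m\le n/2$. Otherwise $n$ is odd, one point has multiplicity $(n+1)/2$, and all the others have multiplicity at most $(n-1)/2$. Again $\bar m\le n/2$. Now apply Proposition 5. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A(1).** If $\Lambda$ is unimodular, apply Corollary 6 with $G=0$.

Suppose that $D=\det\Lambda>1$. We embed $\Lambda'=\Lambda^{\oplus8}$ in a unimodular lattice by Zarhin's quaternion trick. Owens and Strle [OS] used a similar gluing to study characteristic covectors.

Write $D-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integer $4\times4$ matrix $B$ with $B^TB=(D-1)I$. Let it act on $(\Lambda^*)^4$, and put
$$L=\{(x,y)\in(\Lambda^*)^4\oplus(\Lambda^*)^4:\ y-Bx\in\Lambda^4\}.$$
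Modulo $\mathbb Z$, the product of two elements $(x,y)$ and $(x',y')$ of $L$ equals $D\,x\cdot x'$, which is an integer. Also $[L:\Lambda']=D^4$ and $\det\Lambda'=D^8$. So $L$ is unimodular.

Let $w=2u$ be a characteristic vector of $L$, and put $G=(\Lambda')^*/L$. The characteristic covectors of $\Lambda'$ form the coset $w+2(\Lambda')^*$. Hence
$$8\mu(\Lambda)=\mu(\Lambda')=\min_{a\in u+G}4\rho(a).\tag{9}$$

Write $L=\bigoplus L_j$, with $L_j$ indecomposable of rank $n_j$. Let $G_j$ be the projection of $G$ to $(L_j)_{\mathbb R}/L_j$.

We claim that each $G_j$ is nonzero. If $G_j=0$, then $L_j$ pairs integrally with $(\Lambda')^*$, so $L_j\subset\Lambda'$. Being unimodular, $L_j$ is then an orthogonal summand of $\Lambda'$. Eichler's theorem gives $L_j\cong\Lambda$, which contradicts $D>1$.

The function $\rho$ is the sum of the corresponding functions for the $L_j$. The components of $w$ are characteristic vectors of the $L_j$, and the uniform measure on $G$ projects to the uniform measure on each $G_j$. By Corollary 6, the average of $4\rho$ over $u+G$ is at most
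$$\sum_j \frac{2n_j}{3}=\frac{16n}{3}.$$
By (9), $\mu(\Lambda)\le2n/3$. ∎

**Proof of Theorem A(2).** By additivity we may assume that $\Lambda$ is indecomposable and not isomorphic to $\mathbb Z$. If $\Lambda$ is not unimodular, part 1 gives $n\le3\delta(\Lambda)$, which suffices.

If $\Lambda$ is unimodular, write $\delta(\Lambda)=8k$ with $k\in\mathbb Z$. Part 1 says that
$$n\le24k+1.$$
Since $n\ge2$, we have $k\ge1$. If $k=1$, then $n\le23$ by [E2, Theorem 1]. If $k\ge2$, then $24k+1\le49k/2$. In both cases $n\le\frac{49}{16}\delta(\Lambda)$.

This gives the upper bound on $N_k$. The lower bound comes from $O_{23}^{\oplus k}$. ∎

**Proof of Theorem B.** Let $\Lambda$ be $H_2(X;\mathbb Z)/\text{torsion}$ with the negative of the intersection form. Ozsváth and Szabó [OSz, Theorem 9.6] proved that every spin$^c$ structure $\mathfrak s$ on $X$ satisfies
$$c_1(\mathfrak s)^2+b_2(X)\le4\,d(Y,\mathfrak s|_Y).$$
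Modulo torsion, the classes $c_1(\mathfrak s)$ are characteristic and fill a coset of $2\Lambda^*$. So they give all the characteristic covectors, and $\delta(\Lambda)\le4d_{\max}(Y)$.

Write $\Lambda=\mathbb Z^r\oplus\Lambda_0$, where $\Lambda_0$ has no vectors of norm 1. Then $\delta(\Lambda_0)=\delta(\Lambda)$, and Theorem A gives
$$\operatorname{rank}\Lambda_0\le\tfrac{49}{4}\,d_{\max}(Y).$$

The cokernel of $H^2(X,Y)\to H^2(X)$ injects into $H^2(Y)$ and surjects onto $\Lambda^*/\Lambda$. Hence $\det\Lambda_0$ divides $|H_1(Y;\mathbb Z)|$. By Hermite's theorem, there are only finitely many lattices of bounded rank and determinant. ∎

Two sharper questions remain open: whether $N_k=23k$, and whether the exceptional point in Theorem C occurs only for intermediate Jacobians of cubic threefolds.
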